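# Random-field-induced order at a temperature independent of the field strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** The XY model in a uniaxial Gaussian random field of small strength $\varepsilon$ is known to order perpendicular to the field in dimensions two and three, when $\beta$ is at least about $\varepsilon^{-2}$. We remove the dependence of $\beta$ on $\varepsilon$. On $\mathbb Z^2$, at every sufficiently low fixed temperature, every sufficiently weak nonzero field produces order, and we find the exponent of the magnetization. On $\mathbb Z^d$, $d\ge3$, we prove order throughout the ordered phase of the pure model, with at most countably many exceptional temperatures.

## 1. Results

Write $\sigma_x=e^{i\theta_x}=(v_x,u_x)$, and let $(h_x)$ be independent standard Gaussians, with expectation $\mathbb E$. Let $\mu_N^h$ be the measure on spins in $\Lambda_N=[-N,N]^d$, with spins $e_1=(1,0)$ outside, and weight
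$$\exp\Big(\beta\sum_{\langle xy\rangle}\sigma_x\cdot\sigma_y+\beta\varepsilon\sum_xh_xu_x\Big).$$
The *pure* model is the case $\varepsilon=0$.

**Previous results.** Crawford proved order along $e_1$ for a Kac model [4] and on $\mathbb Z^3$ [6]. Crawford and Ruszel [7] proved it on $\mathbb Z^2$. The lattice results require $\beta\ge\beta_0(\varepsilon)$, with $\beta_0(\varepsilon)$ of order $\varepsilon^{-2}$ up to logarithms. The nonrigorous analysis of Minchau and Pelcovits [17] suggests that order persists at a fixed temperature as $\varepsilon\to0$. This question and the case $d\ge4$ are left open in [5], and [7] regards the suggestion as incorrect. I know of no later improvement. We prove that the suggestion is correct.

For $z\in\ell\mathbb Z^d$, let $\bar\sigma_z$ be the average spin in $z+[-\ell,2\ell)^d$. We prove order in the form
$$\limsup_{N\to\infty}\ \max_{z\in\ell\mathbb Z^d,\ |z|_\infty\le N-64\ell}\ \mathbb E\,\mu_N^h\big[\,|\bar\sigma_z-me_1|^2\big]\le\xi m^2.\tag{1.1}$$

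**Theorem 1.** *Let $d=2$ and $\xi\in(0,1)$. There is $\beta_0(\xi)<\infty$ such that, for every $\beta\ge\beta_0$ and every $0<\varepsilon<\varepsilon_0(\beta,\xi)$, (1.1) holds with*
$$\ell\asymp\varepsilon^{-1/(1-\Delta)},\qquad m\asymp\varepsilon^{\Delta/(1-\Delta)}.$$
*Here $\varepsilon_0>0$, $\Delta=1/(4\pi K)$, and $K=K(\beta)\sim\beta$ is the effective stiffness in (A) below. The implied constants depend on $\beta$ and $\xi$.*

**Theorem 2.** *Let $d\ge3$. Suppose that the pure model has spontaneous magnetization $m^*(\beta)>0$ and that its pressure is differentiable at $\beta$. For every $\xi\in(0,1)$ and all sufficiently small $\varepsilon>0$, (1.1) holds with $\ell\asymp\varepsilon^{-1}$ and $m=m^*(\beta)$.*

By convexity, differentiability fails for at most countably many $\beta$. In both theorems, Fatou's lemma and ergodicity of $h$ show that almost surely some Gibbs state breaks the symmetry $v\mapsto-v$.

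The threshold $\varepsilon_0$ is not quantitative, and no uniformity in $\beta$ is claimed. The regime $\beta\to\infty$ at fixed $\varepsilon$ remains that of [6, 7].

**Method.** Integrating out the field produces an anisotropy favouring $\pm e_1$, a positive-temperature version of the mechanism in [6, 7]. We express this anisotropy as an increasing function of the sign clusters of $v$. The main new tools are a comparison of boundary conditions at cost $e^{C\beta L^{d-2}}$ (Lemma 4), and a proof that local magnetization is carried by one local cluster (Lemma 7). We conclude by coarse-graining in the style of Pisztora [19], under the joint law of field and spins as in [8].

### Quoted results on the pure model

**(A) Planar scaling limit** ([18, Theorem 1.2] and the paragraph after it). For large $\beta$ there are $A_0,K>0$, with $K/\beta\to1$ as $\beta\to\infty$, such that the following holds. Take the pure model on $[-n,n]^2$ with boundary angles $0$, and let $G_n$ be the inverse Dirichlet graph Laplacian. Then
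$$n^{-2}\sum_xA_0e^{G_n(x,x)/2K}\sigma_xf(x/n)\longrightarrow V(f),\qquad f\in C_c^\infty((-1,1)^2),$$
jointly in law and in all mixed moments. Here $V={:}e^{i\Phi/\sqrt K}{:}$, normalized to have mean $1$, and $\Phi$ is the Gaussian field whose covariance is the inverse Dirichlet Laplacian.

This result is from a 2026 preprint. It is used only for Theorem 1, in Lemmas 1 and 5. All other inputs are classical.

**(B) Phase inequality** [13, 16]. For weights $\exp\sum_nJ_n\cos(n\cdot\theta-\phi_n)$, with integer vectors $n$ and $J_n\ge0$, we have $|\langle e^{ip\cdot\theta}\rangle_{J,\phi}|\le\langle\cos p\cdot\theta\rangle_{J,0}$ for every integer vector $p$. The right side increases in $J$. Differentiating shows that $Z(J,\phi)/Z(J,0)$ decreases in $J$.

**(C) Inputs for $d\ge3$.** Let $\mu^+$ be the infinite-volume state with boundary condition $e_1$.

1. If the pressure is differentiable at $\beta$, the ergodic Gibbs states are the rotations of $\mu^+$ [10, 16].
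2. Fix a continuous local function and $\delta>0$. Its average over a cube of side $n$ exceeds by $\delta$ its largest expectation in a translation-invariant Gibbs state with probability at most $e^{-cn^d}$. This holds for large $n$, with fixed or periodic boundary conditions [12, §15.5].
3. On an even torus, exponential moments of linear functionals vanishing on constants are at most those of the two-component free field $\varphi$ with weight $e^{-\beta\|\nabla\varphi\|^2/2}$ [11].
4. The partition function with complex fields $\sum_x(a_xv_x+b_xu_x)$ is nonzero if $\operatorname{Re}a_x>|\operatorname{Im}b_x|$ for all $x$ [14].

## 2. Conventions and concentration

Let $L$ be a power of two and put $s=\beta L^{d-2}$. **The word "eventually" and the symbol $o(\cdot)$ refer to the following limit: $L\to\infty$ if $d\ge3$, and $L\to\infty$ followed by $\beta\to\infty$ if $d=2$.** Thus $s\to\infty$. All other parameters are fixed first, and all estimates are uniform in boundary conditions. Unless stated otherwise, constants depend only on $d$, and also on $\beta$ if $d\ge3$. An event is *negligible* if, for each $M$, its probability is eventually at most $e^{-Ms}$.

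A cube is a lattice set $Q=z+[0,r)^d$. Put $Q^\circ=z+(0,r)^d$ and $s_Q=\beta r^{d-2}$. For odd $j$, let $jQ$ be the concentric cube of side $jr$. A cube is *macroscopic* if its corners are fixed dyadic rational multiples of $L$ and its side is at most $L$. A *pure measure on $Q$* is the pure Gibbs measure in $Q^\circ$ with arbitrary fixed spins outside. We write $w_Q$ for the one with boundary spins $e_2=(0,1)$.

Let $m_j(r)=\langle\cos j\theta_0\rangle$ in $(-r,r)^d$ with boundary spins $e_1$, and $m_j(0)=1$. By (B), $m_j$ decreases, and it bounds $|\langle\sigma_0^j\rangle|$ for any boundary condition on this box. Put $m=m_1(L)$ and
$$\sigma_Q=(v_Q,u_Q)=\frac1{m|Q|}\sum_{x\in Q}\sigma_x,\qquad\chi_Q=\frac1{m^2|Q|}\sum_{x\in Q}\cos2\theta_x.$$
Let $r_0$ be the largest power of two below $L(s\log s)^{-1/d}$. Tile $\mathbb Z^d$ by *cells* of side $r_0$. Eventually every macroscopic cube is a union of cells.

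We use the following spin-wave bound. Let $f$ be a real function on a finite domain and its boundary, and let $Z^f,\mu^f$ refer to boundary angles $f$. If $H$ depends only on spins in $\{f=0\}$, then
$$Z^f\mu^f[e^H]\ge Z^0\exp\big(\mu^0[H]-\tfrac\beta2\|\nabla f\|^2\big).\tag{2.1}$$
To see this, substitute $\theta\mapsto\theta+f$ and use Jensen's inequality and $\mu^0[\sin\nabla\theta]=0$.

**Lemma 1.** *For each $\delta>0$, eventually, for all $0\le r\le r_0$,*
$$m_1(r)\le(1+\delta)m\Big(\frac{2r_0}{r+1}\Big)^\delta,\qquad m_2(r)\le Cm^2\Big(\frac{2r_0}{r+1}\Big)^\delta.$$
*If $d=2$, then $C$ can be replaced by $o(1)$, and we set $\varrho=0$. If $d\ge3$, then $\varrho:=\lim_rm_2(r)/m_1(r)^2<1$.*

*Proof.* Let $d=2$. Locally uniformly, $G_n(x,x)=\frac1{2\pi}\log(n\,\mathrm{CR}(x/n))+c+o(1)$, where CR is the conformal radius. For $|x|_\infty\le\delta n$, monotonicity places $\langle\sigma_x\rangle$ between $m_1(\lceil(1+\delta)n\rceil)$ and $m_1(\lfloor(1-\delta)n\rfloor)$. The first moment in (A), with $f\ge0$ supported near $0$, therefore gives
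$$m_1(n)\sim A_0^{-1}e^{-G_n(0,0)/2K}\sim c_\beta n^{-\Delta}.\tag{2.2}$$
The McBryan–Spencer complex shift [15] by $2G_n(0,\cdot)/\beta$ gives $m_2(n)\le\exp[-(2-O(\beta^{-2}))G_n(0,0)/\beta]$. For large $\beta$ this is at most $C_\beta n^{-3\Delta}$, so $m_2(n)/m_1(n)^2\to0$.

Since $\Delta\to0$ and $(L/r_0)^\Delta\to1$, the bounds follow for $r$ above a $\beta$-dependent constant. For bounded $r$, their right sides diverge as $L\to\infty$.

For $d\ge3$ the bounds follow from $m_1(r)\downarrow m^*>0$. Put $m_j^*=\lim_rm_j(r)$ and $F(z)=\mu^+[e^{z\sigma_0}]=\sum_jm_j^*z^j/j!$. Apply (C4) and Hurwitz's theorem with boundary spins $e^{i\psi}$, $|\psi|\le\pi/2$. This gives $F(e^{i\psi}z)\ne0$ for $\operatorname{Re}z>0$, so all zeros $z_i$ of $F$ are negative reals.

By Hadamard factorization, $m_2^*-(m^*)^2=(\log F)''(0)=-\sum_iz_i^{-2}$. If there were no zeros, then $m_j^*=(m^*)^j$. This is impossible: the density of $\theta_0$ is entire, so its Fourier coefficients decay faster than exponentially. ∎

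**Lemma 2.** *Let $\mu$ be a pure measure on a cell $q$, and let $u'$ be an independent copy of $u$. Eventually, each of $\sigma_q$, $\chi_q$ and $O_q=(m^2|q|)^{-1}\sum_{x\in q}u_xu'_x$ has mean bounded by $C$, and is sub-Gaussian about its mean with variance proxy $C$. Moreover,*
$$\frac1{m^2|q|}\sum_{x\in q}|\mu[\sigma_x]|^2\le1+o(1),\qquad\text{and }\ \mu[\chi_q]=o(1)\text{ if }d=2.\tag{2.3}$$

*Proof.* Bound $|\mu[\sigma_x^j]|$ by $m_j$ at the distance from $x$ to the boundary, and sum using Lemma 1. This gives the assertions about means.

Next reveal, for $j=0,1,\dots$, the spins outside the interiors of the dyadic subcubes of side $2^{-j}r_0$. The $j$th martingale increment is a sum of $2^{dj}$ conditionally independent centred terms. The same bound with $\delta=1/10$ shows that each term is at most $C2^{-dj+j/5}$. Hoeffding's lemma gives the variance proxy $C\sum_j2^{-dj+2j/5}<\infty$. ∎

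Let $\mathcal F$ be generated by the spins outside the interiors of the cells under consideration. Given $\mathcal F$, the cells are independent. So for macroscopic $Q$ and any mixture $\mu$ of pure measures on $Q$,
$$\mu\big(|\sigma_Q-\mu[\sigma_Q|\mathcal F]|+|\chi_Q-\mu[\chi_Q|\mathcal F]|>t\ \big|\ \mathcal F\big)\le6e^{-c_Qt^2s\log s},\tag{2.4}$$
where $c_Q>0$ depends on $|Q|/L^d$. In particular $\{|\sigma_Q|>1+\delta\}$ and $\{|\chi_Q|>C\}$ are negligible. Also, for fixed $T>0$, eventually
$$\mu\big[e^{Ts(|\sigma_Q|^2-1)}\big]\le e^{o(s)},\qquad\mu\big[e^{Ts|\chi_Q|}\big]\le e^{CTs}.\tag{2.5}$$

## 3. Clusters and boundary conditions

Given the spins, open each edge independently with probability $1-e^{-2\beta(v_xv_y)_+}$. Call the result $\omega$, and define $\omega'$ in the same way from $u$. Given $(u,\omega)$, the signs of $v$ are constant on the clusters of $\omega$. They are independent and uniform unless fixed by the boundary. This remains true with the random field.

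An *admissible measure* on a finite set $\Gamma$ is defined as follows. Fix spins outside $\Gamma$ with $v\ge0$ and partition them into classes. Use the pure weight, treating the sign of $v$ on each class as an additional dynamical variable. For a cube $Q$ we take $\Gamma=Q^\circ$. Admissible measures are mixtures of pure measures, and $w_Q$ is admissible.

**Markov property.** Suppose there is no field in $\Gamma$. Condition on $u$ outside $\Gamma$ and on $\omega$ on the edges not touching $\Gamma$. The remaining measure is admissible, except that the sign of one class may be fixed. This exception does not affect the law of $(u,\omega)$.

The *mass* of a cluster $\mathcal C$ in $Q$ is $(m|Q|)^{-1}\sum_{x\in\mathcal C\cap Q}|v_x|$. Define
$$X_Q=\text{the largest mass in $Q$ of a cluster of }\omega|_{(3Q)^\circ}.$$
This is increasing in $(|v|,\omega)$.

Take any two clusters of any restriction of $\omega$. Given $(u,\omega)$, with probability at least $1/8$ the value $v_Q$ is at least their total mass. Hence, for macroscopic $Q$ and under admissible measures,
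$$\{u_Q^2+X_Q^2>1+\delta\}\ \text{ and }\ \{\text{some two clusters have total mass}>1+\delta\text{ in }Q\}\ \text{ are negligible.}\tag{3.1}$$
Here and below, "two clusters" includes the case of one.

The next lemma is a variant of known inequalities [1, 3, 9]. Consider a finite multigraph with weight $\exp\sum_{e=xy}(J_ev_xv_y+I_eu_xu_y)$, and with single-spin laws invariant under both coordinate reflections. Define $\omega,\omega'$ using these couplings. Spins supported on $\{\pm e_1\}$ or $\{\pm e_2\}$ are Ising spins, so this setting includes boundary classes and external fields.

**Lemma 3.** *Let $\mu$ have couplings $J,I\ge0$, and let $\tilde\mu$ have couplings $\tilde J\ge J$ and $|\tilde I|\le I$.*

*(a) The triple $(|v|,\omega,-\omega')$ is positively associated under $\mu$, and is stochastically larger under $\tilde\mu$. Also $\tilde\mu[v_xv_y]\ge\mu[v_xv_y]$ and $\tilde\mu[u_xu_y]\le\mu[u_xu_y]$.*

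*(b) If $\tilde J=J$ on an edge set $E$, the $\tilde\mu$-law of $(|v|,\omega|_E)$ has an increasing density with respect to its $\mu$-law.*

*Proof.* Put $a=|v|$ and $b=|u|$. Given $a$, the two sets of signs are independent Ising models with couplings $J_ea_xa_y$ and $I_eb_xb_y$. The density of $a$ is proportional to the product $Z_J(a)Z_I(b)$ of their partition functions. By Griffiths' inequalities, $\log Z_J$ and $\log Z_I$ have nonnegative mixed second derivatives. So $a$ satisfies the FKG lattice condition. Random-cluster measures are associated and increase with their couplings, which proves association.

Differentiation and the Griffiths–Ginibre comparison show that $Z_{\tilde J}/Z_J$ increases in $a$ and that $Z_{\tilde I}/Z_I$ decreases in $b$. So $a$ is stochastically larger under $\tilde\mu$. Given $a$, the $\tilde\mu$-law of $\omega'$ is the random-cluster measure for $|\tilde I|$, conditioned on the decreasing event that no open cycle is frustrated. This proves domination. The two-point bounds follow from $\tilde\mu[v_xv_y]=\tilde\mu[a_xa_y;x\leftrightarrow y\text{ in }\omega]$ and $\tilde\mu[u_xu_y]\le\tilde\mu[b_xb_y;x\leftrightarrow y\text{ in }\omega']$, both of which are equalities for $\mu$.

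The density in (b) is proportional to
$$\frac{Z_{\tilde I}(b)}{Z_I(b)}\ \mu\Big[e^{\sum_e(\tilde J_e-J_e)v_xv_y}\ \Big|\ a,\omega|_E\Big].$$
The conditional law of the signs of $v$ is a ferromagnet, with coupling $\infty$ on open edges of $E$ and $0$ on closed ones. Griffiths' inequalities show that the density is increasing. ∎

**Lemma 4 (comparison of boundary conditions).** *Let $Q\subset B$ be macroscopic cubes, with $Q$ at macroscopic distance from $B^c$. For every admissible $\mu$ on $B$ and every function $F\ge0$ of $(u,\omega)|_Q$,*
$$\mu[F]\le e^{C_1s}w_B[F].$$
*The constant $C_1$ depends only on the rescaled cubes.*

*Proof.* Choose cubes $Q\subset Q'\subset Q''\subset B$ with macroscopic gaps. Constants in this proof depend on these cubes.

*Step 1: removing the signs of $u$.* Let $\mathcal N$ be the event that no $\omega'$-path joins $Q$ to $(Q')^c$. Condition on $(u,\omega)$ off the annulus $Q'\setminus Q$. By Lemma 3(a), the conditional probability of $\mathcal N$ is at least its probability with boundary spins $e_2$ on both sides.

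That probability equals the ratio of the annulus partition functions with boundary spins $(e_2,-e_2)$ and $(e_2,e_2)$. By (2.1) it is at least $e^{-Cs}$. Thus $\mu[F]\le e^{Cs}\mu[F1_{\mathcal N}]$.

Let $\zeta=(|v|,\omega,\omega')|_{Q''}$. On $\mathcal N$, given $\zeta$, the $\omega'$-clusters meeting $Q$ have independent uniform signs. So $\mu[F1_{\mathcal N}|\zeta]$ does not depend on the boundary condition $\tau$ of $\mu$. It remains to bound by $e^{Cs}$ the density of the $\mu$-law of $\zeta$ with respect to its $w_B$-law.

*Step 2: the density.* Let $Z(\tau)$ be the partition function in $B^\circ$. Let $Z(\zeta,\tau)$ be the partition function in $B^\circ\setminus Q''$, with one Ising sign for each $\omega$-cluster and each $\omega'$-cluster of $\zeta$. All signs are averaged uniformly. The density is
$$\frac{Z(\zeta,\tau)}{Z(\zeta,e_2)}\cdot\frac{Z(e_2)}{Z(\tau)}.$$
By the two-point bounds of Lemma 3(a), the first ratio increases when we raise a $v$-coupling or lower a $u$-coupling of these inner Ising spins. Lower the $u$-couplings to $0$, raise the $v$-couplings to $\beta$, and couple all inner $v$-signs together with infinite strength. The inner boundary condition becomes $\pm e_1$. By symmetry, and since $Z(e_2)=Z(e_1)$, the density is at most
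$$\frac{Z(e_1,\tau)}{Z(\tau)}\cdot\frac{Z(e_1)}{Z(e_1,e_2)}.$$
Up to a factor independent of $\tau$, the first ratio here is the density of $\sigma|_{Q''}$ at the constant configuration $e_1$. This equals $\sum_p\mu[e^{ip\cdot\theta}]$, which by (B) is largest for $\tau=e_1$. So the density is at most $Z(e_1,e_1)/Z(e_1,e_2)$, and this is at most $e^{Cs}$ by (2.1). ∎

## 4. Stiffness

Divide a macroscopic cube $B$ into $k^d$ equal macroscopic cubes $P$, where $k\ge2$. Write $P\sim P'$ if they share a face, and put
$$\mathcal E=k^{2-d}\Big[\sum_{P\sim P'}|\sigma_P-\sigma_{P'}|^2+\sum_P\big|1-|\sigma_P|^2\big|+\sum_P\big|\chi_P-\varrho(1-2u_P^2)\big|\Big].$$

**Lemma 5.** *There is $C_0$ such that for all $B$, $k$ and $M\ge1$, eventually*
$$w_B\big(\mathcal E\le C_0M\text{ and }\max_P|\sigma_P|\le2\big)\ge1-e^{-Ms_B}.$$

We call these configurations *$M$-regular*.

*Proof for $d=2$.* By (2.3) and (2.4), the last sum in $\mathcal E$ is at most $1$ and $\max|\sigma_P|\le2$, outside a negligible event. The other sums are rotation invariant, so we may take boundary spins $e_1$.

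Let $B$ have side $2n$, and rescale it to $(-1,1)^2$. By (A) and (2.2), jointly in law as $L\to\infty$,
$$\sigma_P\to V(g1_P)/|P|,\qquad g(x)=\Big(\frac{L\,\mathrm{CR}(0)}{n\,\mathrm{CR}(x)}\Big)^\Delta.$$
To justify the nonsmooth test functions, note that (B) gives $|\langle\sigma_x\overline{\sigma_y}\rangle|\le m_1(r)^2$. Here $r$ is the minimum of $\lfloor|x-y|_\infty/2\rfloor$ and the distances of $x,y$ to the boundary. By (2.2), this kernel divided by $m^2$ is bounded in the rescaled $L^2$ norm. So test functions may be approximated in $L^2$. Note also that $g\to1$ in $L^2$ as $\beta\to\infty$.

Use the white-noise decomposition of $\Phi$. Let $\Phi_t$ have covariance $\int_t^\infty p_r\,dr$, where $p_r$ is the Dirichlet heat kernel, and put $V_t={:}e^{i\Phi_t/\sqrt K}{:}$. For $t\le1$ we have $|V_t|^2\le Ct^{-\Delta}$. As $t\downarrow0$, $V_t(f)$ is a continuous martingale converging to $V(f)$. Its quadratic variation between $t$ and $0$ is at most
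$$K^{-1}\int_0^t\|fV_r\|_2^2\,dr\le CK^{-1}t^{1/2}\|f\|_2^2.$$

Fix $t=t(k,M)$ small and put $\psi=\Phi_t/\sqrt K$. For large $\beta$, except with probability $e^{-2M\beta}$, each limiting $\sigma_P$ is then within $k^{-2}$ of the average of $e^{i\psi}$ over $P$. In that case Poincaré's inequality bounds the first two sums in $\mathcal E$ by $C\|\nabla\psi\|_2^2+C$.

Finally, $\|\nabla\Phi_t\|_2^2$ has the law of $\sum_je^{-t\lambda_j}g_j^2$, where the $\lambda_j$ are the Dirichlet eigenvalues and the $g_j$ are independent standard Gaussians. Hence $\mathbb P(\|\nabla\psi\|_2^2>8M)\le C_te^{-2MK}$. The portmanteau theorem finishes the proof.

*Proof for $d\ge3$.* Fix $\delta>0$. Tile $B$ by cubes $R$ whose side $r$ is a large fixed power of two. Under $w_B$, and under the periodic measure on $B$, except with probability $e^{-c'L^d}$,
$$\operatorname{avg}_R\Big(\big|1-|\sigma_R|^2\big|+\big|\chi_R-\varrho(1-2u_R^2)\big|\Big)\le\delta.\tag{4.1}$$
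Indeed, $m\to m^*$, and by (C1) and the ergodic theorem the expected summand tends to $0$ as $r\to\infty$, uniformly over translation-invariant Gibbs states. Then (C2) controls the average over all translates of $R$. This controls the average over the tiling, since a shift by at most $\delta'r$ changes the summand by at most $C\delta'$.

Let $W$ range over the unions $P\cup P'$ with $P\sim P'$. Put
$$\mathcal D=k^{2-d}\sum_W(1-|\sigma_W|^2),\qquad\mathcal G=k^{2-d}\sum_W\operatorname{avg}_{R\subset W}|\sigma_R-\sigma_W|^2.$$
On (4.1) we have $\mathcal D\le\mathcal G+Ck^2\delta$. By Poincaré's inequality, the nonnegative quadratic form $\mathcal G$ satisfies $s_B\mathcal G\le C\beta\|\nabla\sigma\|^2$.

Take $t=cs_B$, with $c$ small and independent of $k,r,B$. Gaussian linearization of $\mathcal G$ and (C3) give
$$\langle e^{t\mathcal G}\rangle_{\rm per}\le\mathbb Ee^{t\mathcal G(\varphi)}\le e^{2t\,\mathbb E\mathcal G(\varphi)}\le e^{Ctk^2r^{2-d}}.$$
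Since $\mathcal D$ is bounded and $\delta,1/r$ are arbitrarily small, $\langle e^{t\mathcal D}\rangle_{\rm per}\le e^{o(s)}$.

Up to constants, $e^{-t\mathcal D}$ is a ferromagnetic weight and $e^{t\mathcal D}$ is the same weight with phases $\pi$. Pinning $B\setminus B^\circ$ turns the periodic measure into a rotation of $w_B$. So (B) and Jensen's inequality give
$$\frac{w_B[e^{t\mathcal D}]}{w_B[e^{-t\mathcal D}]}\le\frac{\langle e^{t\mathcal D}\rangle_{\rm per}}{\langle e^{-t\mathcal D}\rangle_{\rm per}}\le\langle e^{t\mathcal D}\rangle_{\rm per}^2.$$
By (2.5), $w_B[e^{-t\mathcal D}]\le e^{o(s)}$. Therefore $w_B(\mathcal D>2M/c)\le e^{-2Ms_B+o(s)}$.

Outside a negligible event, all $|\sigma_P|^2\le1+k^{-2}$, and (4.1) holds with $\delta=k^{-2}$. The identity
$$1-|\sigma_W|^2=\tfrac14|\sigma_P-\sigma_{P'}|^2+\tfrac12(1-|\sigma_P|^2)+\tfrac12(1-|\sigma_{P'}|^2)$$
then bounds the first two terms of $\mathcal E$ by $CM$ when $\mathcal D\le2M/c$. It follows that
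$$\operatorname{avg}_P\operatorname{avg}_{R\subset P}|\sigma_R-\sigma_P|^2=\operatorname{avg}_R|\sigma_R|^2-\operatorname{avg}_P|\sigma_P|^2\le CMk^{-2}.$$
Together with (4.1), this bounds the third term. ∎

**Lemma 6.** *Given $E_0,\delta>0$, there is $\gamma>0$ such that the following holds for all large $k$. Suppose $\mathcal E\le E_0$, $\max|\sigma_P|\le2$, and $\operatorname{avg}_P(u_P-b)^2\le\gamma$ for some $b\in[-1,1]$. Then $\big||v_B|-\sqrt{1-b^2}\big|\le\delta$.*

*Proof.* We use the Modica–Mortola trick. Put $a=\sqrt{1-b^2}$ and $\phi(v)=\int_0^v|a^2-t^2|\,dt$. The hypotheses give $\operatorname{avg}(a^2-v_P^2)^2\le C(\gamma+E_0k^{-2})$. Also
$$|\phi(v_P)-\phi(v_{P'})|\le|v_P-v_{P'}|\big(|a^2-v_P^2|+4|v_P-v_{P'}|\big).$$
By the $L^1$ Poincaré and Cauchy–Schwarz inequalities, the average of $|\phi(v_P)-\phi(v_{P'})|$ over all pairs is at most $C\sqrt{E_0(\gamma+E_0k^{-2})}+CE_0/k$. Since $|v-v'|^3\le C|\phi(v)-\phi(v')|$, the $v_P$ are close on average to their mean $v_B$. Hence $v_B^2$ is close to $a^2$. ∎

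We also apply Lemma 6 to subcubes of $B$ of comparable size. Restriction increases $\mathcal E$ by at most a constant factor.

## 5. Local magnetization is carried by a local cluster

**Lemma 7.** *Given $\delta,M>0$, there is $T$ with the following property. For every cube $Q$ with $Q$ and $3Q$ macroscopic, eventually, for every admissible $\mu$ on $3Q$ and every unit vector $e=(a,b)$ with $a\ge0$,*
$$\mu\big[e^{Ts_Q(\sigma_Q\cdot e-1)};\,X_Q<a-\delta\big]\le e^{-Ms_Q}.$$

*Proof.* We may assume $b\ge0$ and $a>\delta$. Put $w=w_{3Q}$ and $D=\{X_Q<a-\delta\}$. We first show that for each $M_1\ge1$ there is $\gamma>0$, independent of $Q$, such that eventually
$$w(\sigma_Q\cdot e\ge1-\gamma,\ D)\le3e^{-M_1s_Q}.\tag{5.1}$$

Subdivide $3Q$ finely into cubes $P$. If the configuration is $M_1$-regular and $\sigma_Q\cdot e\ge1-\gamma$, then $\operatorname{avg}_{P\subset Q}|\sigma_P-e|^2\le3\gamma$. In particular $\operatorname{avg}_{P\subset Q}(u_P-b)^2\le3\gamma$.

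Fix $(u,\omega)$ with this last property, and suppose that the conditional probability of regularity exceeds $1/2$. Under $w$ the clusters in $(3Q)^\circ$ have independent uniform signs. So $v_Q$ is a Rademacher sum with largest coefficient $X_Q$. Given $\delta'>0$, Lemma 6 with $\gamma$ small shows that every regular choice of signs has $||v_Q|-a|\le\delta'$.

Some two regular choices differ only in the sign of the largest cluster. Hence either $X_Q\ge a-\delta'$ or $X_Q\le\delta'$. The sum has variance at least $(\delta-\delta')^2/2$. So in the second case, the Berry–Esseen theorem bounds the conditional probability of $||v_Q|-a|\le\delta'$ by $C\delta'/\delta$. This is a contradiction for small $\delta'$, so $D$ fails.

By Markov's inequality, the event in (5.1) thus has probability at most three times that of irregularity. Lemma 5 gives (5.1).

Now put $H=Ts_Q(\sigma_Q\cdot e-1)$. The event $D$ is decreasing. Lemma 3(a), applied to the measures tilted by $e^H$, gives
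$$\mu[e^H;D]\le\mu[e^H]\,\frac{w[e^H;D]}{w[e^H]}.$$
By (2.5), $\mu[e^H]$ and $w[e^{2H}]$ are at most $e^{o(s)}$. With boundary spins $e$, the mean of $H$ is nonnegative, by monotonicity and $m=m_1(L)$. So (2.1) gives $w[e^H]\ge e^{-Cs_Q}$, with $C$ independent of $T$. By (5.1) and Cauchy–Schwarz,
$$w[e^H;D]\le e^{-T\gamma s_Q}+e^{-M_1s_Q/2+o(s)}.$$
Choose $M_1$ large, and then $T$ large. ∎

From now on $B=[-L/2,L/2)^d$. Divide it into $k^d$ cubes $Q$, with $k$ a power of two. Put $Y_Q=(1-X_Q^2)_+$ if $3Q\subset B$, and $Y_Q=1$ otherwise.

**Proposition 8.** *Given $\delta,M>0$, for all large $k$, eventually the following holds. Under every admissible measure on $B$, with probability at least $1-e^{-Ms}$,*
$$\operatorname{avg}_Q\Big(|u_Q^2-Y_Q|+|\chi_Q-\varrho(1-2Y_Q)|\Big)\le\delta.\tag{5.2}$$

*Proof.* It suffices to obtain $C\delta$ on the right. Outside a negligible event every summand is at most $C$, so the cubes within $\delta L$ of $B^c$ contribute at most $C\delta$. Lemma 4 applies to the remaining sum, with a constant independent of $k$. Since $M$ is arbitrary, it is enough to treat $w_B$.

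Take $T$ from Lemma 7 with parameters $(\delta,2)$, and put $\gamma=\min(\delta/2,1/(2T))$. Let $Q_1,\dots,Q_n$ have disjoint enlargements $3Q_i\subset B$, and let $e^i=(a_i,b_i)$ be unit vectors. Then
$$w_B\Big[\prod_ie^{Ts_Q(\sigma_{Q_i}\cdot e^i-1)}1\{X_{Q_i}<|a_i|-\delta\}\Big]\le(2e^{-2s_Q})^n.\tag{5.3}$$

To prove this, first average over the signs given $(u,\omega)$. This produces a product of hyperbolic cosines, which can only increase when each $a_i$ is replaced by $|a_i|$. Represent the resulting nonnegative $v$-fields for $i\ne1$ by bonds to a ghost spin $e_1$. Condition on these bonds and on $(u,\omega)$ outside $(3Q_1)^\circ$. What remains is an admissible measure with at most one class conditioned to have sign $+$. So Lemma 7 bounds the first factor by $2e^{-2s_Q}$, and we iterate.

Call $Q$ *defective* if $3Q\subset B$, $||\sigma_Q|-1|\le\gamma$ and $X_Q<|v_Q|-2\delta$. If $\delta k^d$ cubes are defective, then $n\ge\delta(k/3)^d$ of them have disjoint enlargements. For each of these, choose $e^i$ from a fixed $\gamma$-net with $|\sigma_{Q_i}-e^i|\le2\gamma$. By (5.3) and a union bound, the probability of this event is at most
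$$C(k,\gamma)\exp(-\delta3^{-d}k^2s).$$
For large $k$ this is eventually below $e^{-2Ms}$.

By Lemma 5, for large $k$ and except with probability $e^{-2Ms}$, at most $\delta k^d$ cubes have $||\sigma_Q|-1|>\gamma$, and $\operatorname{avg}|\chi_Q-\varrho(1-2u_Q^2)|\le\delta$. Every other nondefective cube with $3Q\subset B$ has $u_Q^2+X_Q^2\ge1-C\delta$. The matching upper bound is (3.1). This proves (5.2). ∎

## 6. The one-box estimate

Fix $0<\delta_0\le3^{-d}/10$, and put $\ell=L/64$ and $P=[0,\ell)^d$. Call $B$ *good* if

1. $X_{3P}\ge1-\delta_0$, and
2. in each of the $3^d$ translates of $P$ forming $3P$, any two clusters of $\omega|_{11P}$ have total mass at most $1+\delta_0$.

Otherwise call $B$ *bad*. For parameters $S,\delta>0$, define two functions of $(u,\omega)|_B$:
$$\mathcal U=-\frac S4\chi_B-\frac{(1-\delta)S}2\operatorname{avg}_Qu_Q^2,\qquad\mathcal W=-\frac S4\chi_B-\frac S2\operatorname{avg}_QY_Q.$$
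They will bound the effect of the random field from above and below.

**Proposition 9.** *There are $\kappa\ge1$, $\delta\in(0,1)$ and $k$ such that eventually, for all $S\in[\kappa s,4\kappa s]$ and all admissible $\mu$ on $B$,*
$$\mu[e^{\mathcal U};B\text{ bad}]\le e^{-s}\mu[e^{\mathcal W}].$$

*Proof. Step 1.* For each $M$ there is $\gamma>0$ such that, for all large $k$, eventually every admissible $\mu'$ on $13P$ satisfies
$$\mu'\big(B\text{ bad},\ \operatorname{avg}_{Q\subset3P}Y_Q\le\gamma\big)\le e^{-Ms}.\tag{6.1}$$
By (3.1), failure of condition 2 is negligible. So is the event that $u_Q^2>Y_Q+\gamma$ for some $Q\subset3P$. By Lemma 4 it therefore suffices to show, for a given $M_1$, that
$$w_{13P}\big(X_{3P}<1-\delta_0,\ \operatorname{avg}_{Q\subset3P}u_Q^2\le2\gamma\big)\le e^{-M_1s}.$$

Apply Lemma 7 to $3P$ with $e=e_1$, and use the symmetry $v\mapsto-v$. This gives $\gamma'>0$ such that $\{|v_{3P}|\ge1-\gamma',\,X_{3P}<1-\delta_0\}$ has probability at most $e^{-2M_1s}$. For small $\gamma$, Lemmas 5 and 6 with $b=0$ show that $\operatorname{avg}_{Q\subset3P}u_Q^2\le2\gamma$ forces $|v_{3P}|\ge1-\gamma'$, except with probability $e^{-2M_1s}$. This proves (6.1), with $\gamma$ independent of $k$.

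*Step 2.* Put
$$A=-\tfrac12(1-\varrho)S\,\operatorname{avg}_QY_Q=A_{\rm in}+A_{\rm out},$$
where $A_{\rm in}$ collects the terms with $3Q\cap13P\ne\varnothing$. Both parts are nonpositive and increasing in $(|v|,\omega)$. For large $k$, $A_{\rm in}$ depends only on $15P$.

Let $\mu^{e_1}$ be the pure measure on $B$ with boundary spins $e_1$. Lemma 3(b), association under $w_B$, and Lemma 4 for $15P\subset B$ give
$$\mu[e^A]\ge\mu[e^{A_{\rm out}}]\,w_B[e^{A_{\rm in}}]\ge e^{-C_1s}\mu[e^{A_{\rm out}}]\,\mu^{e_1}[e^{A_{\rm in}}].$$
We have $\mu^{e_1}[v_Q]\ge1$ and $\mu^{e_1}[|\sigma_Q|^2]\le1+o(1)$, so $\mu^{e_1}[u_Q^2]=o(1)$. Proposition 8 then gives $\mu^{e_1}[e^{A_{\rm in}}]\ge\frac12e^{-\delta S}$ for large $k$.

Take $M=C_1+3$ and $\gamma$ from Step 1. Choose $\kappa\ge1$ with $\frac12(1-\varrho)(3/64)^d\gamma\kappa\ge M$. Then $\operatorname{avg}_{Q\subset3P}Y_Q>\gamma$ implies $A_{\rm in}\le-Ms$. Conditioning outside $(13P)^\circ$ and using (6.1), we obtain
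$$\mu[e^A;B\text{ bad}]\le2e^{-Ms}\mu[e^{A_{\rm out}}]\le4e^{-3s+\delta S}\mu[e^A].$$

*Step 3.* On the event (5.2), both $\mathcal U$ and $\mathcal W$ are within $C\delta S$ of $A-\varrho S/4$. Also $-S/2\le A\le0$, and $\mu[e^{2\mathcal U}]\le e^{CS}$ by (2.5).

Apply Proposition 8 with its rate equal to a large multiple of $\kappa$. By Cauchy–Schwarz, the complement of (5.2) then contributes at most $e^{-3s-\varrho S/4}\mu[e^A]$ to $\mu[e^{\mathcal U}]$. It contributes at most half of $\mu[e^A]$. Hence
$$\mu[e^{\mathcal U};B\text{ bad}]\le Ce^{-3s+C\delta S}\mu[e^{\mathcal W}].$$
Choose $\delta$ so that $C\delta S\le s$, and finally choose $k$ large. ∎

## 7. Integrating out the field

Fix $\kappa,\delta,k$ as in Proposition 9. Given $\varepsilon$, let $L$ be the smallest power of two with $\beta\varepsilon^2m_1(L)^2L^2\ge\kappa$. Then $L\to\infty$ as $\varepsilon\to0$. With $\eta=\beta\varepsilon$,
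$$S:=\eta^2m^2L^d\in[\kappa s,4\kappa s],\qquad\alpha^2:=\eta^2m^2r_0^d\le4\kappa/\log s\to0.\tag{7.1}$$

**Lemma 10.** *Let $\langle\cdot\rangle$ be a pure measure on a cell $q$. Put $Z_q=\langle e^{\eta\sum_qh_xu_x}\rangle$ and $\mathcal V_q=\frac{\eta^2}2\sum_{x\in q}\operatorname{Var}(u_x)$. Eventually, for $0<\lambda\le1$,*
$$\mathbb E\big[(Z_qe^{-\mathcal V_q})^{-\lambda}\big]\le\exp(C\lambda^2\alpha^2+C\alpha^3).$$

*Proof.* Put $\Theta=\frac{\eta^2}2\sum_q(u_x^2-\langle u_x^2\rangle)=-\frac{\alpha^2}4(\chi_q-\langle\chi_q\rangle)$ and $b=\eta^2\sum_q\langle u_x\rangle^2\le C\alpha^2$. Define
$$\Xi_t=\big\langle e^{\Theta+t\eta\sum_qh_xu_x-\frac12t^2\eta^2\sum_qu_x^2}\big\rangle\big/\langle e^\Theta\rangle.$$
Then $\mathbb E\Xi_t=1$. Since $\langle e^\Theta\rangle\ge1$, we have $Z_q\ge e^{\mathcal V_q+b/2}\Xi_1$. For $t\le5$, Lemma 2 gives
$$\mathbb E\Xi_t^2=\langle e^{\Theta+\Theta'+t^2\alpha^2O_q}\rangle/\langle e^\Theta\rangle^2=1+t^2b+O(\alpha^4).$$

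The Ornstein–Uhlenbeck operator with correlation $1/5$ maps $\Xi_5$ to $\Xi_1$. Hypercontractivity gives $\|\Xi_1-1\|_6\le\|\Xi_5-1\|_2\le C\alpha$. Reverse hypercontractivity [2] and Hölder's inequality give $\|\Xi_1\|_{-8}\ge\|\Xi_5\|_{1/2}\ge1/\mathbb E\Xi_5^2\ge c$.

Now use the Taylor bound
$$x^{-\lambda}\le1-\lambda(x-1)+\tfrac{\lambda(\lambda+1)}2(x-1)^2+|x-1|^3(1+x^{-4}).$$
It gives $\mathbb E\Xi_1^{-\lambda}\le\exp(\frac{\lambda(\lambda+1)}2b+C\alpha^3)$. Multiply by $e^{-\lambda b/2}$. ∎

Let $B_1,\dots,B_n\subset\Lambda_N$ be disjoint translates of $B$ by vectors in $\ell\mathbb Z^d$. Let $\nu$ be $\mu_N^h$ with the field set to zero in these boxes. Let $\mathbb E'$ integrate only the field in these boxes.

**Proposition 11.** *There is a fixed $\lambda>0$ such that eventually, for all $N$, all such boxes, and all events $E$ of spins and bonds,*
$$\mathbb E'\mu_N^h(E)\le\Bigg(e^{sn/2}\,\frac{\nu[e^{\sum_i\mathcal U_i};E]}{\nu[e^{\sum_i\mathcal W_i}]}\Bigg)^\lambda.$$

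*Proof.* All sums below run over $\bigcup_iB_i$. Write $\mu_N^h(E)=Z_E/Z$, where $Z_E=\nu[e^{\eta\sum h_xu_x};E]$. Put $z_0=e^{n\eta^2L^d/4}$.

*Numerator.* Let $g_Q=|Q|^{-1/2}\sum_{x\in Q}h_x$. Then
$$\eta\sum_{x\in Q}h_xu_x\le\eta\sum_{x\in Q}h_x(u_x-mu_Q)+\frac\delta2\eta^2m^2|Q|u_Q^2+\frac{g_Q^2}{2\delta}.$$
So $Z_E\le G\tilde Z$, where $G=\exp\sum_Qg_Q^2/(2\delta)$ and $\tilde Z$ is formed from the first two terms. Gaussian integration and $u_x^2=(1-\cos2\theta_x)/2$ give
$$\mathbb E'\tilde Z=z_0\,\nu[e^{\sum\mathcal U_i};E].$$

*Denominator.* Apply Lemma 10 to the conditional measures of the cells given $\mathcal F$, and put $\mathcal V=\sum_q\mathcal V_q$. The ratio $Z/\nu[e^{\mathcal V}]$ is an average of $\prod_qZ_qe^{-\mathcal V_q}$ under a probability measure that does not depend on the integrated field. By convexity of $x^{-3\lambda}$ and independence, for $3\lambda\le1$,
$$\mathbb E'Z^{-3\lambda}\le\nu[e^{\mathcal V}]^{-3\lambda}e^{(C\lambda^2S+o(s))n}.$$

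By (2.3) and Jensen's inequality, the part of $\mathcal V$ coming from one box is at least
$$\frac{\eta^2L^d}4-\frac S4\nu[\chi_B|\mathcal F]+\frac S2\operatorname{avg}_Q\big(\nu[v_Q|\mathcal F]^2-1\big)-o(s).$$
By (2.4), the exponential of this expression is at least
$$e^{\eta^2L^d/4-o(s)}\ \nu\Big[\exp\Big(-\frac S4\chi_B+\frac S2\operatorname{avg}_Q(v_Q^2-1)\Big)\ \Big|\ \mathcal F\Big].$$
Multiply over the boxes, which are conditionally independent, and integrate. Then apply Jensen's inequality given $(u,\omega)$, using $\nu[v_Q^2|u,\omega]\ge1-Y_Q$. This gives
$$\nu[e^{\mathcal V}]\ge z_0e^{-o(s)n}\nu[e^{\sum\mathcal W_i}].$$

*Conclusion.* Since $\mu_N^h(E)\le\mu_N^h(E)^\lambda$, Hölder's inequality gives
$$\mathbb E'\mu_N^h(E)\le(\mathbb E'G^{3\lambda})^{1/3}(\mathbb E'\tilde Z)^\lambda(\mathbb E'Z^{-3\lambda})^{1/3}.$$
Choose $\lambda\le\delta/6$ so small that $C\lambda S\le s/4$. Then $\mathbb E'G^{3\lambda}\le2^{k^dn/2}=e^{o(s)n}$, and the proposition follows. ∎

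## 8. Proof of Theorems 1 and 2

Take $\delta_0=\min(\xi/4,3^{-d}/10)$. Let $\mathbf P=\mathbb E\mu_N^h$ be the joint law of field, spins and bonds. Let $\mathcal Z=\{z\in\ell\mathbb Z^d:|z|_\infty\le N-L\}$ and $P_z=z+P$. Call $z$ good if $z+B$ is good.

**Bad sites are rare.** For $n$ disjoint boxes, apply the Markov property and Proposition 9 to one box at a time. This gives
$$\nu[e^{\sum\mathcal U_i};\text{all bad}]\le e^{-sn}\nu[e^{\sum\mathcal W_i}].$$
By Proposition 11, all $n$ boxes are bad with $\mathbf P$-probability at most $e^{-\lambda sn/2}$. Any $n$ sites of $\mathcal Z$ include at least $n/64^d$ whose boxes are disjoint. So any $n$ given sites are all bad with probability at most $p^n$, where $p=o(1)$ uniformly in $N$.

Suppose $z,z'\in\mathcal Z$ are not joined by a nearest-neighbour path of good sites. Then one of them is bad, or a $*$-connected set of bad sites separates them in $\mathcal Z$ [20]. Such a set of size $n$ lies within $Cn$ steps of $z$ or $z'$. The probability of this event is therefore at most $\sum_{n\ge1}Cn^d(Cp)^n=o(1)$, uniformly in $z,z',N$.

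**Good clusters join.** For good $z$, let $\mathcal C_z$ be the cluster realizing $X_{3P_z}$. Its masses in the $3^d$ subcubes of $3P_z$ are each at most $1+\delta_0$, and their average is at least $1-\delta_0$. So each is at least $0.8$.

If $z,z'$ are good neighbours, then $\mathcal C_z$ and $\mathcal C_{z'}$ both lie in $11P_z$ and both have mass at least $0.8$ in $P_z$. By condition 2 they are connected.

**They join the boundary.** Choose $n_N\to\infty$ sites $z'$ on a face of $\mathcal Z$, together with disjoint connected subgraphs $W_{z'}\supset P_{z'}$. We require each $W_{z'}$ to contain a vertex outside $\Lambda_N$ and to have size bounded in terms of $L$. By the preceding steps and Markov's inequality, with probability $1-o(1)$ the site $z$ is good and the full cluster containing $\mathcal C_z$ meets at least half of the $W_{z'}$.

Now fix $\beta,\varepsilon$ and let $N\to\infty$. Given $u$, an edge is open with probability at least $\tanh(\beta|v_xv_y|)$, whatever the state of the other edges. Let $\pi_{z'}$ be the product of these numbers over the edges of $W_{z'}$. The conditional density of each $\theta_x$ is at most $e^{4d\beta+2\eta|h_x|}$. So for each $\gamma>0$ there is $\pi_0>0$, independent of $N$ and $z'$, with $\mathbf P(\pi_{z'}<\pi_0)\le\gamma$. Except with probability $4\gamma$, at most a quarter of the $\pi_{z'}$ are below $\pi_0$.

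Given such a $u$, explore the cluster of a vertex $x\in3P_z$. On first reaching a set $W_{z'}$, reveal all its edges. They are all open with conditional probability at least $\pi_{z'}$. Hence the probability that the cluster meets half of these sets but misses the boundary is at most $(1-\pi_0)^{n_N/4}$.

Sum over $x$, let $N\to\infty$, and then let $\gamma\to0$. We conclude that for large $N$, uniformly in $z$, with probability $1-o(1)$ the site $z$ is good and $\mathcal C_z$ is connected to the boundary.

**Moments.** Given $(u,\omega)$, the mean of $v_{3P_z}$ is the mass in $3P_z$ of the boundary cluster. So for large $N$,
$$\mathbb E\mu_N^h[v_{3P_z}]\ge1-\delta_0-o(1).$$

Apply Proposition 11 with $n=1$ to $E=\{|\sigma_{3P_z}|>1+t\}$. By (2.5), $\nu[e^{2\mathcal U}]\le e^{CS}$ and $\nu[e^{\mathcal W}]\ge e^{-CS}$. With Cauchy–Schwarz and (2.4), for each fixed $t_0>0$ we eventually get
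$$\mathbf P(|\sigma_{3P_z}|>1+t)\le\exp\big(\lambda(C\kappa s-ct^2s\log s)\big)\qquad\text{for all }t\ge t_0.$$
Hence $\mathbb E\mu_N^h[|\sigma_{3P_z}|^2]\le1+o(1)$. Combining the two moment bounds,
$$\limsup_{N\to\infty}\ \max_{z\in\mathcal Z}\ \mathbb E\mu_N^h\big[|\sigma_{3P_z}-e_1|^2\big]\le2\delta_0+o(1).$$
Since $\bar\sigma_z=m\sigma_{3P_z}$, (1.1) holds eventually.

For $d=2$, "eventually" means for all $\beta\ge\beta_0(\xi)$ and then all sufficiently small $\varepsilon$. By (2.2) and (7.1), $\varepsilon L^{1-\Delta}\asymp1$ and $m\asymp L^{-\Delta}$. This proves Theorem 1.

For $d\ge3$, it means for all sufficiently small $\varepsilon$ at the given $\beta$. Here $L\asymp\varepsilon^{-1}$ and $m\to m^*$, so $m$ may be replaced by $m^*$. This proves Theorem 2. ∎
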